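\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cn}{\mathbf{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ds}{\,\mathrm{d}s}
\newcommand{\dH}{\,\mathrm{d}\mathcal{H}}

\begin{document}

\title[Generic Plateau laws in dimension four]
{Local minimizers of the interface energy obey Plateau's laws in generic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
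We prove that Plateau's laws hold in dimension four when the ambient metric is generic.
For a residual set of smooth metrics, every $L^1$-local minimizer of the interface energy,
with prescribed exterior data or with prescribed volumes, has only simplicial singularities:
at each point, its tangent cone is the Voronoi partition generated by the vertices of a regular simplex.
For the Euclidean metric this is false, as Brakke's hypercube cone shows.
The proof uses neither a classification of minimizing cones nor a maximum principle.
We show that every non-simplicial cone carries a slowly decaying Jacobi field which is not a translation.
If such a singularity survived all small changes of the metric, this field would force
the minimizer to move against a suitably applied force.
\end{abstract}

\keywords{Optimal partitions, Plateau's laws, generic regularity, isoperimetric clusters}

\maketitle
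\tableofcontents

\section{Introduction}

Plateau's laws are the basic structural fact about soap films in three-space:
sheets meet in threes along curves, and these curves meet in fours at points.
In this paper, we show that their natural analog holds in dimension four as soon as the ambient metric is \emph{generic}.

\medskip

Building on Almgren's regularity theory~\cite{Almgren}, Taylor~\cite{Taylor} proved Plateau's laws in $\R^3$.
In higher dimensions, Simon~\cite{Simon93} and Colombo, Edelen, and Spolaor~\cite{CES} showed that
triple and tetrahedral junctions account for all singularities up to a set of ambient codimension four.
In dimension four, this leaves isolated points whose tangent cones have no translation symmetry.
Two such cones are known to be minimizing, both thanks to paired calibrations:
the cone over the $2$-skeleton of the regular simplex, by Lawlor and Morgan~\cite{LM},
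and the cone over the $2$-skeleton of the hypercube, by Brakke~\cite{Brakke}.
According to Valfells~\cite{Valfells}, there are no other piecewise linear ones.
Unlike in $\R^3$, however, the faces of a stationary cone in $\R^4$ need not be flat,
and to our knowledge the classification of minimizing cones is open.
This has been the obstacle to a four-dimensional version of Taylor's theorem, see the discussion in~\cite{CS}.
The restriction to simplicial singularities also appears as a hypothesis in the work of Milman and Neeman~\cite{MN2} on multi-bubbles.

\medskip

Our starting point is the work of Fischer, Hensel, Laux, and Simon~\cite{FHLS},
who characterized the $L^1$-local minimizers of the interface energy in the plane as the networks obeying Plateau's laws.
We determine the singularities of such local minimizers in dimension four for generic metrics.
Theorem~\ref{thm:dirichlet} states that all of them are simplicial in the Dirichlet problem,
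even if the metric may only vary within a conformal class.
Theorem~\ref{thm:volume} gives the same conclusion under volume constraints, and so in particular for isoperimetric clusters.
Thus the hypercube cone disappears under perturbation, and so does every minimizing cone in $\R^4$ that has not been found yet.

\medskip

The main difficulty is the absence of a maximum principle.
For two phases, singularities are removed by pushing the minimizer to one side,
as in the works of Hardt and Simon~\cite{HS}, Smale~\cite{Smale}, and Chodosh, Mantoulidis, and Schulze~\cite{CMS}.
Partitions cannot be ordered in this way.
What remains is the elementary fact that if $\chi$ minimizes $E_g$ and $\chi'$ minimizes $E_{g'}$ in the same class, then
\begin{equation}\label{eq:monotone}
(E_{g'}-E_g)[\chi']\le (E_{g'}-E_g)[\chi].
\end{equation}
In other words, a minimizer yields to an applied force.

\medskip

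We use this as follows.
Write two nearby minimizers as graphs over the same cone, each centered at its own singular point, and let $e^{-s}$ be the distance to that point.
To first order, the component of their difference along an eigenfunction of the link solves
\[
\ddot z-3\dot z-\mu z=b,
\]
where $b$ is generated by the change of metric.
Inequality~\eqref{eq:monotone} becomes $\int e^{-3s}bz\ds\le0$.
Now suppose $\mu<0$.
Then all nonzero solutions of the homogeneous equation are unbounded as $s\to\infty$,
so persistence of the singularity forces $z$ to vanish beyond the support of $b$.
For a narrow bump $b\geq 0$, this gives $\int e^{-3s}bz\ds>0$, a contradiction.
The only escape is that the eigenfunction is a translation, in which case the singular point simply moves.
We show that the simplicial cone is the only one for which this escape is always available.

\medskip

Several ideas are taken from earlier work.
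Comparing the number of slowly decaying Jacobi fields with the number of translations is central to the papers of
Li and Wang~\cite{LW} and Carlotto, Li, and Wang~\cite{CLW}, which treat cones with smooth links.
Testing the second variation of a cluster with piecewise constant fields is a familiar device, see~\cite{MN1,Wang}.
We also need uniqueness of tangent cones, for which we adapt Simon's argument~\cite{Simon83} to links with junctions.

\medskip

We do not show that the good set of metrics is open.
We also do not treat unequal surface tensions, generic boundary data for a fixed metric, or dimensions above four.

\section{Main results \& definitions}

\subsection{Main results}

Throughout, $M$ is a closed, connected, smooth manifold of dimension four, and $P\ge2$ is the number of phases.
Spaces of metrics carry the $C^\infty$ topology.
A set is residual if it contains a countable intersection of open dense sets; such a set is dense.

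\begin{theorem}\label{thm:dirichlet}
Let $D\subset M$ be open and let $\chi^0$ be a partition of $M$.
Let $\mathcal G$ be the space of all smooth Riemannian metrics on $M$, or any conformal class of such metrics.
Then for all $g$ in a residual subset of $\mathcal G$, every local minimizer of $E_g$ among the partitions
which agree with $\chi^0$ outside $D$ obeys Plateau's laws in $D$ in the sense of Definition~\ref{def:plateau}.
\end{theorem}

Placing a bounded domain $D\subset\R^4$ in a flat torus, we obtain Plateau's laws for the energy $\int_\Sigma e^f\dH^3$ with a generic smooth function $f$.
By~\cite{Brakke}, the conclusion can fail for $f=0$.

\begin{theorem}\label{thm:volume}
Let $v_1,\dots,v_P>0$ have sum one.
Then for all $g$ in a residual subset of the space $\mathcal G$ of all smooth Riemannian metrics on $M$,
every local minimizer of $E_g$ among the partitions with volumes $v_i\operatorname{vol}_g(M)$ obeys Plateau's laws in $D=M$.
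\end{theorem}

In particular, an isoperimetric cluster in a generic four-manifold has at most five chambers meeting at any point,
and five of them meet at only finitely many points.

\subsection{Basic definitions}

\begin{definition}[Partitions and local minimizers]
A \emph{partition} is a map $\chi\in BV(M;\{0,1\}^P)$ with $\sum_i\chi_i=1$.
Its energy is $E_g[\chi]:=\frac12\sum_i\int_M|\nabla\chi_i|_g$, and its \emph{interface} $\Sigma$ is the support of $\sum_i|\nabla\chi_i|$.
We write $\mathcal K(g)$ for the class of partitions admitted in Theorem~\ref{thm:dirichlet} or in Theorem~\ref{thm:volume}.
A \emph{local minimizer} is a $\chi\in\mathcal K(g)$ which minimizes $E_g$ in some $L^1$-neighborhood of $\chi$ in $\mathcal K(g)$.
\end{definition}

\begin{definition}[Cones and Plateau's laws]\label{def:plateau}
A \emph{minimizing cone} is a dilation-invariant partition of $\R^4$ which minimizes the Euclidean energy under compactly supported changes.
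It is \emph{simplicial of order} $k\in\{0,\dots,4\}$ if its nonempty phases are the sets $\{y:q_i\cdot y=\max_jq_j\cdot y\}$,
where the $q_i$ are the vertices of a regular $k$-simplex with unit edges.
It is \emph{pointed} if it is invariant under no nonzero translation, and \emph{exceptional} if it is not simplicial.

A partition \emph{obeys Plateau's laws} in $D$ if at every point of $D$ it has a unique tangent cone and this cone is simplicial.
\end{definition}

By the results recalled in Theorem~\ref{thm:reg}, exceptional cones are pointed,
and near a point of order $k\le3$ a local minimizer is $C^{1,\alpha}$-diffeomorphic to its tangent cone.
Near a point of order four, Lemma~\ref{lem:unique} below shows that it is a graph over the cone whose scale-invariant $C^{1,\alpha}$ norm tends to zero.
In particular, such points are isolated.

\medskip

We next introduce coordinates around a pointed minimizing cone $\Cn$.
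Its \emph{link} $\Gamma$ is the intersection of its interface with $S^3$.
By Theorem~\ref{thm:reg}, $\Gamma$ consists of finitely many compact $C^{1,2\alpha}$ surfaces with corners.
Its tangent cone at any point is a plane, a union of three half-planes at $120^\circ$, or the tetrahedral cone.

Triangulate $\Gamma$ compatibly with its junctions and pass to the barycentric subdivision.
This gives a closed model triangle $\triangle$ and $C^{1,2\alpha}$ embeddings $\gamma_\tau\colon\triangle\to\Gamma$, $\tau=1,\dots,N$,
such that two triangles with a common edge have the same parametrization on one side of $\triangle$.
The triangle $\tau$ separates two phases $i(\tau)<j(\tau)$, and $n_\tau$ denotes its unit normal pointing into the first.
We identify maps $\triangle\to\R^N$ with functions on $\Gamma$.
For a side $e$ of $\triangle$ and $x\in e$ we set
\begin{align*}
\hat V_e&:=\{X\in(\R^4)^N: X_\tau=X_{\tau'}\text{ whenever }\gamma_\tau=\gamma_{\tau'}\text{ on }e\},\\
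V_e&:=\{(n_\tau(x)\cdot X_\tau)_\tau:X\in\hat V_e\}\subset\R^N.
\end{align*}
The space $V_e$ does not depend on $x$.
It is described by continuity across the edges inside a sheet and by the vanishing of the oriented sum along the triple edges.
We put
\[
\HH:=\{w\in H^1(\triangle;\R^N):w\in V_e\text{ on each side }e\},\qquad \XX:=\HH\cap C^{1,\alpha}(\triangle;\R^N).
\]

Given a small $\eps_0>0$, we construct in Section~\ref{sec:gauge} a smooth family of linear maps $L(x)\colon\R^N\to(\R^4)^N$ such that
\begin{equation}\label{eq:gauge}
L(x)V_e\subset\hat V_e\ \text{ for }x\in e,\qquad |w^\perp-w|\le\eps_0|w|,\quad\text{where } w^\perp_\tau:=n_\tau\cdot(Lw)_\tau.
\end{equation}
The value of $\eps_0$ is fixed in Section~\ref{sec:loj}.
For small $w\in\XX$, the maps
\[
G_\tau(x,w):=\frac{\gamma_\tau(x)+(L(x)w)_\tau}{|\gamma_\tau(x)+(L(x)w)_\tau|}
\]
fit together to a deformation $\Gamma_w$ of $\Gamma$.
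Let $\A(w)$ be its area.
Then $\A'(0)=0$, and we write
\[
\J:=\A''(0),\qquad \langle w,\zeta\rangle:=\int_\Gamma w^\perp\zeta^\perp\dH^2 .
\]
We use the same letter for the form $\J$ and for the operator it defines with respect to $\langle\cdot,\cdot\rangle$.
Constants $c,C$ may depend on $\Cn$ and on these choices.
Constants $C_0$ depend only on the triangulated link.

\begin{definition}[Graphs over a cone]\label{def:graph}
Let $I\subset[0,\infty)$ be an interval.
A partition is an \emph{$\eps$-graph over $I$} with center $p$ if its interface in the shell $\{y:-\log|y-p|\in I\}$ is the union of the images $\Sigma_\tau$ of the maps
\[
F_\tau(s,x)=p+e^{-s}G_\tau(x,u(s,x)),\qquad (s,x)\in I\times\triangle.
\]
Here $\Sigma_\tau$ separates the phases $i(\tau)$ and $j(\tau)$ as in $\Cn$, each $u(s,\cdot)$ lies in $\XX$, and $\|u\|_{C^{1,\alpha}}\le\eps$.

Suppose in addition that $|p|\le\eps$, that $g$ is a metric with $\|g-\Id\|_{C^2(B_2)}\le\eps$, and that $H\in\R^N$ satisfies $|H|\le\eps$.
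Let $\zeta$ be Lipschitz, compactly supported in the interior of $I$, with $\zeta(s,\cdot)\in\HH$.
Let $Z$ be the velocity of the variation $u+te^{3s}\zeta$, and set
\[
\mathcal V[\zeta]:=\delta E_g(Z)-\sum_\tau H_\tau\int_{\Sigma_\tau}g(Z,n)\dH^3_g .
\]
We call $(p,u,g,H)$ a \emph{stationary $\eps$-graph} if $\mathcal V=0$.
\end{definition}

A local minimizer which is a graph satisfies $\mathcal V=0$, with $H$ given by its mean curvatures.
Indeed, $Z$ extends to an ambient Lipschitz field, and the first variation formula holds for such fields by mollification.
We write $\dot u=\partial_su$, $\nabla u=\nabla_xu$, and $Du=(\dot u,\nabla u)$.

\subsection{Auxiliary results}

In this subsection, $\Cn$ is a pointed minimizing cone and $\eps$ is small.

\begin{lemma}[Ellipticity]\label{lem:gauge}
For each $\eps_0$ there is $L$ as in~\eqref{eq:gauge}. Moreover,
\[
\J(w,\zeta)=\int_\Gamma\nabla^\Gamma w\cdot\nabla^\Gamma\zeta+\int_\triangle \mathsf E\nabla w\cdot\nabla\zeta+\text{terms of lower order},
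\]
where all coefficients are in $C^{0,\alpha}$ and $|\mathsf E|\le C_0\eps_0$.
In particular, for small $\eps_0$ the form $\J$ satisfies G\aa rding's inequality on $\HH$ and has discrete spectrum.
\end{lemma}

\begin{lemma}[Graph representation]\label{lem:graph}
For each $\eps>0$ there is $\delta>0$ with the following property.
Let $\chi$ be a local minimizer, and take coordinates centered at a point of $D$ with $|g(0)-\Id|\le\delta$.
Then for all sufficiently large $a$, the bound $\|\chi(e^{-a}\cdot)-\Cn\|_{L^1(B_1)}\le\delta$ implies that $\chi$ is an $\eps$-graph over $[a+1,a+3]$ with center $0$.
The graph functions agree on overlapping intervals.
\end{lemma}

\begin{lemma}[Difference of two graphs]\label{lem:diff}
Let $(p,u,g,H)$ and $(p',u',g',H')$ be as in Definition~\ref{def:graph}. Set $w:=u'-u$ and
\[
\beta(s):=\sup_{|y-p'|=e^{-s}}\big(|g'-g|+e^{-s}|\nabla(g'-g)|\big)(y).
\]
Then
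\begin{equation}\label{eq:diff}
\mathcal V'[\zeta]-\mathcal V[\zeta]=\int_I\Big(\langle\dot w,\dot\zeta+3\zeta\rangle+\J(w,\zeta)-e^{-s}\int_\Gamma(H'-H)\zeta^\perp\Big)\ds+\mathcal R,
\end{equation}
where
\[
|\mathcal R|\le C\int_{I\times\triangle}\big(\eps(|w|+|Dw|+|p'-p|+|H'-H|)+\beta\big)(|\zeta|+|D\zeta|).
\]
If both graphs are stationary and $J'\subset I$ contains the $\varrho$-neighborhood of an interval $J$, where $\varrho\le1$, then
\begin{equation}\label{eq:cacc}
\int_{J\times\triangle}|Dw|^2\le C\int_{J'\times\triangle}\big(\varrho^{-2}|w|^2+|p'-p|^2+|H'-H|^2+\beta^2\big).
\end{equation}
\end{lemma}

The next lemma is the only place where exceptional cones are distinguished from the simplicial one.
For $v\in\R^4$, define $t_v\colon\triangle\to\R^N$ by $t_v^\perp=n\cdot v$.
Since $\Cn$ is pointed, the map $v\mapsto t_v$ is injective.

\begin{lemma}[Slow Jacobi fields]\label{lem:slow}
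We have $t_v\in\HH$ and $\J t_v=-2t_v$.
If $\Cn$ is exceptional, then $\J$ has an eigenfunction $\varphi$ with eigenvalue $\mu\le-2$ which is orthogonal to all $t_v$.
\end{lemma}

The last two lemmas allow us to work with a single cone at all small scales.

\begin{lemma}[\L ojasiewicz inequality]\label{lem:loj}
There is $\theta\in(0,\frac12]$ such that
$|\A(w)-\A(0)|^{1-\theta}\le C\|\A'(w)\|_{\HH^*}$ for all sufficiently small $w\in\XX$.
\end{lemma}

\begin{lemma}[Uniqueness of pointed tangent cones]\label{lem:unique}
If $\Cn$ is a tangent cone of a local minimizer $\chi$ at a point of $D$, then it is the only one.
In normal coordinates, $\chi$ is an $\eps$-graph over $[a(\eps),\infty)$ for every $\eps>0$.
\end{lemma}

\section{Proof of auxiliary results}

\subsection{Ellipticity: Proof of Lemma~\ref{lem:gauge}}\label{sec:gauge}

\textit{Step 1: Construction of $L$.}
Fix $x_0\in\triangle$ and let $\nu X:=(n_\tau(x_0)\cdot X_\tau)_\tau$.
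This map is onto $\R^N$, and it maps $\hat V_e$ onto $V_e$ if $x_0\in e$.
If $x_0$ is the corner $e\cap e'$, it also maps $\hat V_e\cap\hat V_{e'}$ onto $V_e\cap V_{e'}$.
Indeed, around each vertex of $\Gamma$ lying over $x_0$, an element of $V_e\cap V_{e'}$ has one value $w_{ij}=-w_{ji}$ on each sheet, and $w_{ij}+w_{jk}+w_{ki}=0$.
The normals at this vertex are $q_i-q_j$ with affinely independent $q_i$.
Hence $w_{ij}=(q_i-q_j)\cdot X$ for a single vector $X$.

Choose a basis of $V_e\cap V_{e'}$, extend it to bases of $V_e$ and of $V_{e'}$, and extend the union to a basis of $\R^N$.
Lifting these vectors, we get a right inverse $L_{x_0}$ of $\nu$ with $L_{x_0}V_e\subset\hat V_e$ for every side $e$ containing $x_0$.
At points which are not corners, such a right inverse exists trivially.
Patching the $L_{x_0}$ with a fine partition of unity gives~\eqref{eq:gauge}.
The same bases show that Lipschitz maps are dense in $\HH$.

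\textit{Step 2: The principal part of $\J$.}
As in the relative energy method of~\cite{FHLS}, we subtract the flux of an approximate paired calibration.
Patching the vectors $q_i$, we find smooth vector fields $\xi_i$ on $S^3$ such that $\xi_\tau:=\xi_{i(\tau)}-\xi_{j(\tau)}$ satisfies
$|\xi_\tau-n_\tau|\le\eps_0/(1+\|L\|_\infty^2)$ on the triangle $\tau$.
Write
\[
\A(w)=\sum_\tau\int_{\Gamma_{w,\tau}}(1-\xi_\tau\cdot n)+\sum_\tau\int_{\Gamma_{w,\tau}}\xi_\tau\cdot n .
\]
The second sum is the total flux of the $\xi_i$ into their phases.
Its first variation in a direction $Z$ is $\sum_\tau\int(\operatorname{div}\xi_\tau)Z\cdot n$, so it contributes only terms of lower order to $\J$.

Pulled back to $\triangle$, the first integrand is $|\mathbf n|-\xi_\tau\cdot\mathbf n$, where $\mathbf n$ is the cross product of the two partial derivatives of the parametrization.
At $w=0$, its Hessian with respect to $\nabla w$, divided by the area element, equals
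\[
|n_\tau\cdot(L\nabla^\Gamma w)_\tau|^2+O\big(|n_\tau-\xi_\tau|\,\|L\|_\infty^2|\nabla w|^2\big),
\]
with gradients taken in the metric of the triangle $\tau$.
The claim follows from~\eqref{eq:gauge}. \qed

\subsection{Graphs: Proof of Lemmas~\ref{lem:graph} and~\ref{lem:diff}}

For Lemma~\ref{lem:graph}, it suffices to consider a sequence $\chi^m\to\Cn$ as in Theorem~\ref{thm:reg}
and to show that a subsequence consists of graphs over $[1,3]$ with $u^m\to0$ in $C^{1,\alpha}$.
Fix $(s_0,x_0)$ and take the functions $\phi^m_i$ of Theorem~\ref{thm:reg} near each of the points $e^{-s_0}\gamma_\tau(x_0)$.
Consider the system
\[
\Psi^m_\tau(s,x,w):=e^s(\phi^m_{i(\tau)}-\phi^m_{j(\tau)})\big(e^{-s}G_\tau(x,w)\big)=0,\qquad\tau=1,\dots,N .
\]
Near $(s_0,x_0,0)$ and for large $m$ we have $|\partial_w\Psi^m-\Id|\le2\eps_0$, and $\Psi^m(\cdot,\cdot,0)\to0$ in $C^1$.
So there is a unique small solution $u^m(s,x)$.
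It is bounded in $C^{1,2\alpha}$ and tends to zero in $C^{1,\alpha}$.
For $x\in e$, the map $\Psi^m(s,x,\cdot)$ preserves $V_e$, and hence $u^m(s,x)\in V_e$.

For each $s$, the resulting map is $C^1$-close to the inclusion on every triangle.
It sends the sheet between the phases $i,j$ into $\{\phi_i^m=\phi_j^m\}$, and its boundary arcs into the sets $\{\phi_i^m=\phi_j^m=\phi_k^m\}$.
By a degree argument, it therefore parametrizes the corresponding sheet of $\chi^m$.
If $u$ and $\tilde u$ are two small graph functions, then for each $\tau$ the two image points lie on one $C^1$ sheet with normal close to $n_\tau$.
This gives $|(u-\tilde u)^\perp|\le\frac12|u-\tilde u|$, so $u=\tilde u$.
Thus the local solutions fit together, and Lemma~\ref{lem:graph} follows.

\medskip

We turn to Lemma~\ref{lem:diff}.
The Euclidean area of a graph is
\begin{equation}\label{eq:area}
\int_Ie^{-3s}\int_{\Gamma_{u(s)}}\sqrt{1+\mathsf v^2}\dH^2\ds,
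\end{equation}
where $\mathsf v=\dot u^\perp+O(\eps|\dot u|)$ is the normal velocity of $s\mapsto\Gamma_{u(s)}$.
Its second-order Taylor term at $u=0$ is $\frac12\int e^{-3s}(\langle\dot u,\dot u\rangle+\J(u,u))\ds$.
The integrand of $\mathcal V$ is linear in $(\zeta,D\zeta)$.
It depends smoothly on $u$, $Du$, $e^{-s}H$, and the values of $g$ and $e^{-s}\nabla g$ at $F_\tau$, uniformly in $(s,x)$.
The mean value theorem now gives~\eqref{eq:diff}.
Inequality~\eqref{eq:cacc} follows from G\aa rding's inequality by taking $\zeta=\eta(s)^2w$ with a cutoff $\eta$. \qed

\subsection{Slow Jacobi fields: Proof of Lemma~\ref{lem:slow}}

\textit{Step 1: Translations.}
By the construction in the previous subsection, for small $h$ the translate $\Cn+hv$ is a stationary graph over $[1,3]$ with center $0$.
Its graph function satisfies $u_h\to0$ in $C^{1,\alpha}$ and $u_h/h\to e^st_v$ uniformly.
Apply Lemma~\ref{lem:diff} to $u_h$ and $0$.
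It shows that $t_v\in\HH$ and that $e^st_v$ solves $\ddot w-3\dot w=\J w$.
Hence $\J t_v=-2t_v$.

Since the $t_v$ form an invariant subspace of dimension four, it remains to find either an eigenvalue below $-2$ or five eigenvalues not exceeding $-2$.
Let $\eta_m$ be Lipschitz functions on $\triangle$ with values in $[0,1]$ which vanish near the corners and tend to $1$ in $H^1$.
Let $A$ denote the second fundamental form of $\Gamma$ in $S^3$.

\textit{Step 2: Curved links.}
Suppose $A\not\equiv0$.
For each phase $i$, define $w_i$ by $(w_i^\perp)_\tau=\eta_m(\delta_{i,i(\tau)}-\delta_{i,j(\tau)})$.
By Theorem~\ref{thm:second}, the normals are Lipschitz on the support of $\eta_m$, so $w_i$ is a Lipschitz element of $\HH$.
On every triangle we have $\sum_i(w_i^\perp)^2=2\eta_m^2$.
Hence the boundary terms in~\eqref{eq:second} cancel when we sum over $i$, and
\[
\sum_i\big(\J(w_i,w_i)+2\langle w_i,w_i\rangle\big)=2\int_\Gamma|\nabla^\Gamma\eta_m|^2-|A|^2\eta_m^2 .
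\]
This is negative for large $m$, so there is an eigenvalue below $-2$.

\textit{Step 3: Flat links.}
Suppose $A\equiv0$, and let $\Omega_1,\dots,\Omega_Q$ be the components of the complement of the interface of $\Cn$.
For $c\in\R^Q$, define $w\in\HH$ by letting $w^\perp=c_a-c_b$ on every face whose normal points from $\Omega_b$ into $\Omega_a$.
Applying~\eqref{eq:second} to $\eta_mw$ and letting $m\to\infty$ gives $\J(w,w)=-2\langle w,w\rangle$.
These $w$ form a space of dimension $Q-1$, so we are done if $Q\ge6$.

The oriented normals sum to zero around each triple edge, and $S^3$ is simply connected.
Hence there are vectors $q_a$ such that $q_a-q_b$ is the unit normal pointing from $\Omega_b$ into $\Omega_a$ on every common face.
The function equal to $q_a\cdot y$ on $\Omega_a$ is continuous, and it is convex across each face.
It is therefore convex and equals $\max_aq_a\cdot y$.
Since $\Cn$ is pointed, the $q_a$ span $\R^4$ affinely, so $Q\ge5$.
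If $Q=5$, they are affinely independent.
Then any two components share a face, so all distances $|q_a-q_b|$ equal one and $\Cn$ is simplicial. \qed

\subsection{The \L ojasiewicz inequality: Proof of Lemma~\ref{lem:loj}}\label{sec:loj}

We use a Lyapunov--Schmidt reduction in $\XX$.
The additional difficulty is that rotations about a vertex of $\Gamma$ produce a cokernel for the linearized problem.
It does no harm, because surface tension exerts no net torque.

\textit{Step 1: Forces and torques.}
Let $\YY\subset\HH^*$ be the space of functionals $\zeta\mapsto\int_\triangle Y_1\cdot\nabla\zeta+Y_0\cdot\zeta$ with $Y_1\in C^{0,\alpha}$ and $Y_0\in L^\infty$, equipped with the quotient norm.
The map $\A'\colon\XX\to\YY$ is analytic near $0$.

At a vertex of the triangulation, the tangent cone $K\subset\R^3$ of $\Gamma$ is divided into flat sectors of opening less than $\pi$.
These are bounded by rays, whose unit directions we denote by $\mathbf e$.
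Given $Y\in\YY$, freeze $Y_1$ at the vertex and integrate by parts.
The result has the form $\sum_{\mathbf e}\int_{\R_+\mathbf e}f_{\mathbf e}\cdot Z$, where $\zeta_\tau=n_\tau\cdot Z$ on the rays
and $f_{\mathbf e}$ lies in the span of the normals adjacent to $\mathbf e$.
Testing with functions concentrated near the vertex shows that the \emph{forces} $f_{\mathbf e}$ depend only on $Y$.
Let $f(Y)$ be the collection of all forces at all vertices, and let $T(Y)$ be the collection of the \emph{torques} $\sum_{\mathbf e}\mathbf e\times f_{\mathbf e}$.

We claim that for small $w\in\XX$
\begin{equation}\label{eq:torque}
|T(\A'(w))|\le C_0\eps_0|f(\A'(w))| .
\end{equation}
Let $\hat{\mathbf e}$ be the rays of the corresponding tangent cone of $\Gamma_w$, and let $\hat f_{\mathbf e}$ be the sum of the outer conormals along $\hat{\mathbf e}$.
The contributions of the two sides of each sector cancel, so $\sum\hat{\mathbf e}\times\hat f_{\mathbf e}=0$.
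The vector $\hat f_{\mathbf e}$ is orthogonal to $\hat{\mathbf e}$.
If only two sectors meet along the ray, it is also orthogonal to the difference of their conormals.
Hence its angle with the span of the adjacent normals tends to zero with $w$.
By the first variation formula and~\eqref{eq:gauge}, we get $|f(\A'(w))-\hat f|\le C_0\eps_0|\hat f|$.
This implies~\eqref{eq:torque}.

Fix a finite-dimensional complement $\mathbb W$ of $\ker T$ in $\YY$, independently of $\eps_0$.
By~\eqref{eq:torque} and its linearization, for small $\eps_0$ we have
\begin{equation}\label{eq:notorque}
z\in\mathbb W\ \text{ and }\ f(z)\in\{f(\A'(w)),f(\J w)\}\quad\Longrightarrow\quad z=0 .
\end{equation}

\textit{Step 2: Harmonic functions on $K$.}
Call a function on $K$ admissible if it satisfies the conditions defining $V_e$ along the rays,
and harmonic if it is critical for the Dirichlet integral among admissible functions.
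We claim that the homogeneous harmonic functions of degree $\omega\in[0,\frac32]$ are the piecewise constant ones
and the \emph{rotations} $n\cdot(v\times y)$, $v\in\R^3$.

For the plane this is clear.
For three half-planes, the problem splits into one Dirichlet and two Neumann problems, and the claim follows.
For the tetrahedral cone, the arcs of $K\cap S^2$ have length $\vartheta_0=\arccos(-\frac13)$.
The oriented derivative $\psi$ of the function along these arcs is continuous and solves $\psi''=-\omega^2\psi$,
and its outgoing derivatives sum to zero at each node.
If $0<\omega<\pi/\vartheta_0$, then $\psi$ is determined by its four nodal values.
These form an eigenvector of the adjacency matrix of the complete graph with eigenvalue $3\cos(\omega\vartheta_0)$.
Hence $\omega=1$, with multiplicity three, and these solutions are the rotations.
Since $\pi/\vartheta_0>\frac32$, the claim follows.

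An admissible function $\ell$ which is linear on each sector is determined by its values at the points $\mathbf e$.
Pairing the forces of $\zeta\mapsto\int_K\nabla\ell\cdot\nabla\zeta$ with the values of a second such function $\tilde\ell$ gives
$\int_{K\cap S^2}(\ell'\tilde\ell'-\ell\tilde\ell)$.
So the map from $\ell$ to its forces is symmetric, and its kernel consists of the rotations.
Its range is therefore exactly the set of forces with zero torque.

\textit{Step 3: Schauder theory.}
Let $\J_0(w,\zeta):=\int_\Gamma\nabla^\Gamma w\cdot\nabla^\Gamma\zeta+w\zeta$.
We show that $\J_0\colon\XX\to\ker T$ is an isomorphism.
It is injective, and it maps into $\ker T$ by Step~2.
Given $Y\in\ker T$, let $w\in\HH$ be the solution of $\J_0w=Y$.
Away from the vertices, the frozen problem splits into Dirichlet and Neumann problems, so the classical $C^{1,\alpha}$ estimates apply.

Near a vertex, identify $\Gamma$ with $K$ through the differentials of the $\gamma_\tau$.
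By Step~2, we may subtract a piecewise linear function from $w$ to cancel the forces.
Then, for admissible $\zeta$ supported in $B_\rho$,
\[
\Big|\int_K\nabla w\cdot\nabla\zeta\Big|\le C\rho^\alpha\big(\rho+\|\nabla w\|_{L^2(B_\rho)}\big)\|\nabla\zeta\|_{L^2}.
\]
Let $\ell_\rho$ be the rotation which minimizes $\mathsf e(\rho):=\rho^{-1}\|\nabla(w-\ell_\rho)\|_{L^2(B_\rho)}$.
Compare $w$ with its harmonic replacement in $B_\rho$ and separate variables.
By Step~2, for $\vartheta\in(0,\frac12)$ we obtain
\[
\mathsf e(\vartheta\rho)\le C\vartheta^{1/2}\mathsf e(\rho)+C_\vartheta\rho^\alpha\big(1+\mathsf e(\rho)+|\nabla\ell_\rho|\big),\qquad
|\nabla(\ell_{\vartheta\rho}-\ell_\rho)|\le C_\vartheta\mathsf e(\rho).
\]
Since $\alpha<\frac12$, iteration gives a rotation $\ell$ with $\|\nabla(w-\ell)\|_{L^2(B_\rho)}\le C\rho^{1+\alpha}$.
The rescaled classical estimates on dyadic annuli then give $w\in C^{1,\alpha}$.

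\textit{Step 4: Reduction to finite dimensions.}
By G\aa rding's inequality, there is a finite-rank form $\Pi$, built from $L^2$ products with smooth functions, such that $\J+\Pi$ is coercive on $\HH$.
Note that $f(\Pi w)=0$.
Lemma~\ref{lem:gauge} gives
\[
\|(\J+\Pi-\J_0)w\|_\YY\le C_0\eps_0\|w\|_\XX+C\|w\|_{C^1}.
\]
By Step~3, the map $(w,z)\mapsto\J_0w-z$ is an isomorphism $\XX\times\mathbb W\to\YY$, and it does not depend on $\eps_0$.
We now fix $\eps_0$ small.
Then all operators on the segment from this map to $(w,z)\mapsto(\J+\Pi)w-z$ are semi-Fredholm, so the latter has index zero.
It is injective by~\eqref{eq:notorque} and coercivity, and hence an isomorphism.

By the analytic inverse function theorem, for small $\eta$ in the range of $\Pi$ the equation $\A'(w)+\Pi w-z=\eta$ has an analytic solution $(W(\eta),z(\eta))$.
By~\eqref{eq:notorque}, $z(\eta)=0$.
Given a small $w\in\XX$, put $\eta:=\Pi w$ and $w_*:=W(\eta)$.
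Then
\[
(\A'+\Pi)(w)-(\A'+\Pi)(w_*)=\A'(w).
\]
Near $0\in\XX$, the Hessian $\A''$ is close to $\J$ as a form on $\HH$.
So coercivity yields $\|w-w_*\|_\HH\le C\|\A'(w)\|_{\HH^*}$.
Consequently,
\[
|\A(w)-\A(w_*)|\le C\|\A'(w)\|^2_{\HH^*},\qquad |\nabla(\A\circ W)(\eta)|\le C\|\A'(w)\|_{\HH^*}.
\]
The lemma follows from \L ojasiewicz's inequality for the analytic function $\A\circ W$ of finitely many variables. \qed

\subsection{Uniqueness of pointed tangent cones: Proof of Lemma~\ref{lem:unique}}

We work in rescaled normal coordinates in which $\|g-\Id\|_{C^2}$ and the mean curvatures are small.
For integers $m\geq 0$ set
\[
d_m^2:=e^{-m}+\int_{\Sigma\cap\{e^{-m-1}\le|y|<e^{-m}\}}\frac{|y\cdot n|^2}{|y|^5}\dH^3,\qquad R_m:=\sum_{k\ge m}d_k^2 ,
\]
and $\Delta_m:=R_{m-3}-R_{m+2}$.
By the monotonicity formula~\eqref{eq:monformula}, $R_m\to0$.

\textit{Step 1: Decay while $\chi$ is a graph.}
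Suppose that $\chi$ is an $\eps$-graph over $[m-3,m+2]$.
Then $\int|\dot u|^2\le C\Delta_m$ on this interval.
For $|\sigma|\le1$, the function $u(\cdot+\sigma)$ describes a dilate of $\chi$, which is stationary for the dilated metric.
Applying~\eqref{eq:cacc} to $u(\cdot+\sigma)-u$ and integrating in $\sigma$, we find
\[
\int_{m-1}^m\int_{m-1}^m\|u(s)-u(s')\|^2_\HH\ds\ds'\le C\Delta_m .
\]
Next, test $\mathcal V=0$ with $\eta(s)\zeta(x)$, where $\eta$ is a bump function in $(m-1,m)$ with integral one.
In view of~\eqref{eq:area}, this gives $\|\int\eta\,\A'(u(s))\ds\|^2_{\HH^*}\le C\Delta_m$.
The two estimates imply $\int_{m-1}^m\|\A'(u(s))\|_{\HH^*}^2\ds\le C\Delta_m$.

By~\eqref{eq:monformula}, we have $R_m\le C|\A(u(s))-\A(0)|+Ce^{-m}$ for almost every $s\in(m-1,m)$.
Lemma~\ref{lem:loj} therefore gives $R_m^{1-\theta}\le C\Delta_m^{1/2}$.
Since $R_{m-3}\le R_m+\Delta_m$, the same bound holds for $R_{m-3}$. Hence
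\begin{equation}\label{eq:telescope}
d_m\le\Delta_m^{1/2}\le C\Delta_mR_{m-3}^{\theta-1}\le C(R_{m-3}^\theta-R_{m+2}^\theta).
\end{equation}

\textit{Step 2: Conclusion.}
Let $\chi_s:=\chi(e^{-s}\cdot)$.
By the Cauchy--Schwarz inequality, the variation of $s\mapsto\chi_s\in L^1(B_1)$ over $[m,m+1]$ is at most
\[
Ce^{4m}\int_{\Sigma\cap B_{e^{-m}}}|y\cdot n|\dH^3\le C\sum_{k\ge m}e^{-4(k-m)}d_k .
\]
Suppose that $a$ is large and that $\|\chi_s-\Cn\|_{L^1(B_1)}\le\delta$ for $s\in[a,b]$.
By Lemma~\ref{lem:graph}, inequality~\eqref{eq:telescope} holds for all but a bounded number of the integers in $[a,b]$.
For all other indices $k\geq\lfloor a\rfloor$ we use $d_k\le R_{\lfloor a\rfloor}^{1/2}$.
So the variation over $[a,b]$ is at most $CR^\theta_{\lfloor a\rfloor}$, with $C$ independent of $a$ and $b$.
Choose $a$ large with $\chi_a$ close to $\Cn$.
By continuity we may then take $b=\infty$, and so $\chi_s$ converges, necessarily to $\Cn$.
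The last assertion follows from Lemma~\ref{lem:graph}. \qed

\section{Exceptional singularities do not persist: Proof of Theorems~\ref{thm:dirichlet} and~\ref{thm:volume}}

Until the final proof, $\Cn$ is a fixed exceptional cone.
We choose $\kappa\in(0,1)$ such that $\kappa^2-3\kappa$ is not an eigenvalue of $\J$.
We first find a force to which the linearized problem responds with the wrong sign.

\begin{lemma}\label{lem:linear}
For every $B\in L^2((0,1)\times\triangle;\R^N)$, extended by zero, there is exactly one weak solution of
\begin{equation}\label{eq:linear}
\ddot w-3\dot w-\J w=B\ \text{ on }\R,\qquad \sup_{s\in\R}e^{-\kappa s}\|w\|_{L^2((s,s+1)\times\triangle)}<\infty .
\end{equation}
Moreover, there is $h\in C_c^\infty(\{e^{-1}<|y|<1\})$ with the following properties.
It vanishes on the interface $\Sigma_\Cn$ of $\Cn$ and near the junctions, it satisfies $\int_{\Sigma_\Cn}(\partial_nh)\,n\dH^3=0$,
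and for $B^\perp_\tau:=e^{-s}(\partial_nh)(e^{-s}\gamma_\tau)$ the solution of~\eqref{eq:linear} obeys
\begin{equation}\label{eq:wrongsign}
\int e^{-3s}\langle B,w\rangle\ds>0 .
\end{equation}
\end{lemma}

\begin{proof}
In an eigenbasis of $\J$, the equation splits into the equations $\ddot z-3\dot z-\mu_jz=b_j$.
Their characteristic roots are real and different from $\kappa$, or have real part $\frac32$.
This gives uniqueness.
The symbols $(\kappa+i\omega)^2-3(\kappa+i\omega)-\mu_j$ are bounded away from zero, uniformly in $\omega\in\R$ and $j$.
So the Fourier transform gives a solution with $\|e^{-\kappa s}w\|_{L^2}\le C\|B\|_{L^2}$.
In particular, the integral in~\eqref{eq:wrongsign} depends continuously on $B\in L^2$.

Take $\varphi$ and $\mu$ from Lemma~\ref{lem:slow}, and let $B=b(s)\varphi$ with a nonzero bump function $b\ge0$ supported in a short interval.
Since $\mu\le-2$, both characteristic roots have real part at least $1>\kappa$.
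Hence $w=z\varphi$ with
\[
z(s)=\int_s^\infty k(s-\sigma)b(\sigma)\,\mathrm d\sigma,
\]
where $k$ solves the homogeneous equation with $k(0)=0$ and $\dot k(0)=-1$.
As $k$ is positive just to the left of $0$, inequality~\eqref{eq:wrongsign} holds for this $B$.
Moreover, $\int e^{-2s}\langle B,t_v\rangle\ds=0$ for all $v\in\R^4$.

Now approximate $B$ in $L^2$, keeping these four linear conditions, by a source for which $B^\perp$ is a smooth function on $\Sigma_\Cn$
supported away from the cone over the edges of the triangulation.
Such a source comes from a function $h$ as in the statement, and the four conditions say that $\int(\partial_nh)\,n=0$.
\end{proof}

To pass to this linear problem, we need to control the difference of two minimizers at all scales.
The only information available from outside will come from a smooth penalization, which has to degenerate at the junctions.
The next proposition shows that this is enough.

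Let $\Sigma$ be a graph over $[0,\infty)$ with center $0$.
Let $d_0$ be the distance to $\Sigma$, and let $d_1$ be the distance to its \emph{skeleton} $\bigcup_\tau F_\tau([0,\infty)\times\partial\triangle)$.
For a second graph $\Sigma'$ we set
\[
\Lambda(\ell):=\exp(-\ell^{-1/3}),\qquad
\DD^2:=\int_{\Sigma'\cap\{e^{-6}\le|y|\le e^{-1}\}}\Lambda(d_1)\,d_0^2\dH^3 .
\]

\begin{proposition}\label{prop:apriori}
If $\eps$ is small, then any two stationary $\eps$-graphs $(0,u,g,H)$ and $(p',u',g',H')$ over $[0,\infty)$ satisfy
\[
\sup_{s\ge3}e^{-\kappa s}\|w\|_{H^1((s,s+1)\times\triangle)}+|p'|+|H'-H|\le C(\DD+\|\beta\|_\kappa).
\]
Here $w$ and $\beta$ are as in Lemma~\ref{lem:diff}, and $\|\beta\|_\kappa:=\sup_{s\ge0}e^{-\kappa s}\beta(s)$.
\end{proposition}

\begin{proof}
\textit{Step 1: A pointwise estimate.}
Let $I=[2,5]$ and $\triangle_\ell:=\{x\in\triangle:\dist(x,\partial\triangle)\ge\ell\}$.
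Suppose that $(s,x)\in I\times\triangle_\ell$ and $|w|+|p'|\le c_1\ell$, with a small constant $c_1$.
Since $|F'_\tau-F_\tau|\le C(|w|+|p'|)$, we have $d_1(F_\tau')\ge c\ell$.
The point of $\Sigma$ nearest to $F'_\tau$ lies on $\Sigma_\tau$, within distance $2|F'_\tau-F_\tau|$ of $F_\tau$.
On that scale, the normal of $\Sigma_\tau$ differs from $n_\tau(x)$ by $O(\eps^\alpha)$.
Therefore
\begin{equation}\label{eq:pointwise}
|w+e^st_{p'}|\le C\max_\tau d_0(F'_\tau)+C\eps^\alpha(|w|+|p'|).
\end{equation}

\textit{Step 2: Control up to the junctions.}
We claim that for $J_0=[\frac52,\frac92]$
\begin{equation}\label{eq:outer}
\|w\|_{L^2(J_0\times\triangle)}\le C\big(\DD+|p'|+|H'-H|+\|\beta\|_\kappa\big).
\end{equation}
Let $\mathsf m:=\max_{I\times\triangle}|w|$.
We may assume that $|p'|$ is a small multiple of $\mathsf m$, as there is nothing to prove otherwise.
Since $w$ is $2\eps$-Lipschitz, we have $|w|\ge\mathsf m/2$ on a subset of $I\times\triangle_{2\mathsf m/c_1}$ of measure at least $\mathsf m^3$.
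So~\eqref{eq:pointwise} gives $\DD^2\ge c\Lambda(c\mathsf m)\mathsf m^5$.
It follows that for every interval $J\subset I$ and every small $\ell$
\[
\int_{J\times\triangle_\ell}|w|^2\le\exp(C\ell^{-1/3})\DD^2+C|p'|^2 .
\]
Indeed, use~\eqref{eq:pointwise} if $2\mathsf m\le c_1\ell$.
Otherwise, bound the integral by $C\mathsf m^2$ and use the lower bound on $\DD$.
Contracting $\triangle$ onto $\triangle_\ell$ by a homothety, we also have
\[
\int_\triangle|w|^2\le C\int_{\triangle_\ell}|w|^2+C\ell^2\int_\triangle|\nabla w|^2 .
\]

Choose intervals $J_0\subset J_1\subset\dots\subset I$ such that $J_k$ is the $\varrho_k$-neighborhood of $J_{k-1}$, where $\varrho_k=\frac14k^{-2}$.
Put $a_k:=\int_{J_k\times\triangle}|w|^2$.
Combine the last two displays with~\eqref{eq:cacc}, taking for $\ell$ a small multiple of $\varrho_k$.
This yields
\[
a_{k-1}\le\tfrac12a_k+\exp(Ck^{2/3})\DD^2+C\big(|p'|+|H'-H|+\|\beta\|_\kappa\big)^2 .
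\]
The $a_k$ are bounded and $\sum2^{-k}\exp(Ck^{2/3})<\infty$, so~\eqref{eq:outer} follows.

\textit{Step 3: Compactness.}
Let $\|w\|_\kappa:=\sup_{s\ge3}e^{-\kappa s}\|w\|_{L^2((s,s+1)\times\triangle)}$.
This is finite because both interfaces are graphs at \emph{all} small scales.
By~\eqref{eq:cacc} and~\eqref{eq:outer}, it suffices to bound $\mathsf n:=\|w\|_\kappa+|p'|+|H'-H|$.
Suppose that there are sequences with $\eps_j\to0$ and $(\DD_j+\|\beta_j\|_\kappa)/\mathsf n_j\to0$.

By~\eqref{eq:cacc} and~\eqref{eq:outer}, a subsequence of $(w_j,p'_j,H'_j-H_j)/\mathsf n_j$ converges to some $(\hat w,\hat p,\hat H)$.
The convergence is strong in $L^2$ and weak in $H^1$, locally in $s>\frac52$.
By~\eqref{eq:pointwise}, $\hat w=-e^st_{\hat p}$ on $J_0$.
This function solves the homogeneous equation by Lemma~\ref{lem:slow}, so~\eqref{eq:diff} forces $\hat H=0$.
Hence $\hat w$ solves the homogeneous equation, and uniqueness for the component ODEs gives $\hat w=-e^st_{\hat p}$ for all $s>\frac52$.
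Since $\kappa<1$, we conclude that $\hat p=0$ and $\hat w=0$.

Therefore $\|w_j\|_\kappa/\mathsf n_j\to1$, and the supremum is almost attained at points $s_j\to\infty$.
A subsequence of $e^{-\kappa s_j}w_j(s_j+\cdot)/\mathsf n_j$ then converges to a nonzero solution of~\eqref{eq:linear} with $B=0$.
This contradicts Lemma~\ref{lem:linear}.
\end{proof}

We now sort the bad metrics into closed sets.
A \emph{type} consists of $\Cn$, a number $\eps>0$, a chart identifying $\overline{B_2}$ with a subset of $D$,
two numbers $c_*,E_*>0$, and an open ball $\mathcal B\subset L^1(M;\R^P)$, taken with respect to a fixed volume measure.
Let $\mathcal F$ be the set of all $g\in\mathcal G$ for which there is $\chi\in\mathcal K(g)$ such that:
\begin{itemize}[leftmargin=0.7cm]
\item[i)] $\chi$ lies in the closed ball concentric with $\mathcal B$ of half the radius, $E_g[\chi]\le E_*$, and $\chi$ minimizes $E_g$ in $\mathcal K(g)\cap\mathcal B$;
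\item[ii)] in the chart and for the metric $c_*g$, the partition $\chi$ is a stationary $\eps$-graph over $[0,\infty)$.
\end{itemize}

\begin{proposition}\label{prop:nowhere}
There is $\eps(\Cn)>0$ such that for every type with $\eps=\eps(\Cn)$, the set $\mathcal F$ is closed and has empty interior in $\mathcal G$.
\end{proposition}

\begin{proof}
\textit{Step 1: Closedness.}
Let $g_m\in\mathcal F$ converge to $g$.
A subsequence of the corresponding partitions converges in $L^1$ to some $\chi\in\mathcal K(g)$, and ii) passes to the limit by the Arzel\`a--Ascoli theorem.
Property i) passes to the limit by lower semicontinuity, provided that every competitor in $\mathcal K(g)\cap\mathcal B$
is a limit, in $L^1$ and in energy, of competitors in $\mathcal K(g_m)$.
This is trivial for the Dirichlet problem.
Under volume constraints, compose with the diffeomorphisms from Moser's theorem~\cite{Moser}
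which match the normalized volume measures of $g_m$ and $g$; they tend to the identity in $C^1$.

For the rest of the proof, suppose that there are types with arbitrarily small $\eps$ for which $\mathcal F$ has an interior point $g$.
Let $\chi$ be a corresponding partition.
We may assume $c_*=1$.
Translating the chart and changing $\eps$ by a fixed factor, we may also assume that $\chi$ has center $0$.
For each such $\eps$ we choose three small parameters $\lambda,r,t$, in this order.

\textit{Step 2: Admissible perturbations.}
Let $\psi\in C_c^\infty(B_{1/2}\setminus\{0\})$.
For Theorem~\ref{thm:dirichlet}, put $g_\psi:=e^{2\psi/3}g$.
For Theorem~\ref{thm:volume}, define $g_\psi$ by multiplying lengths by $e^{3\psi}$ in the radial direction and by $e^{-\psi}$ on its $g$-orthogonal complement.
This preserves the volume measure.
In both cases $g_\psi\in\mathcal G$ and $\mathcal K(g_\psi)=\mathcal K(g)$.
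The area of a hypersurface is multiplied by
\[
e^\psi\qquad\text{or}\qquad\big((1-\sigma^2)e^{2\psi}+\sigma^2e^{-6\psi}\big)^{1/2}\ge e^{(1-4\sigma^2)\psi},
\]
respectively, where $\sigma$ is the radial component of its unit normal.
For $\sigma=0$, both factors equal $e^\psi$.

\textit{Step 3: Penalization.}
There is a smooth $\Phi\ge0$, supported in $\{e^{-7}<|y|<\frac12\}$, which vanishes on $\Sigma$ and satisfies $\Phi\ge\Lambda(d_1)d_0^2$ for $e^{-6}\le|y|\le e^{-1}$.
To construct it, take a Whitney cover of the complement of the skeleton.
In each ball, $\Sigma$ is empty or a single sheet of constant mean curvature with scale-invariant derivative bounds.
Multiply the squared height over this sheet, or the constant $1$, by a cutoff and by $C\Lambda(C\rho)$, where $\rho$ is the radius of the ball.
The sum is smooth because $\Lambda$ vanishes to infinite order at $0$.

Choose $\lambda>0$ so small that $\bar g:=g_{\lambda\Phi}$ is still an interior point of $\mathcal F$.
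Since $\Phi$ and $\nabla\Phi$ vanish on $\Sigma$, the partition $\chi$ is also a stationary graph $(0,u,\bar g,H)$.

\textit{Step 4: The force.}
Let $h$ and $B$ be as in Lemma~\ref{lem:linear}.
For $r=e^{-S}$ and a function $\tilde h$ close to $h$, put $g':=\bar g_{t\tilde h(\cdot/r)}$.
For any graph $\chi'$ with center $|p'|\ll r$ and graph function $u'$, write
\[
(E_{g'}-E_{\bar g})[\chi']=t\,r^3\,\mathcal I\big(p'/r,\,u'(S+\cdot)\big).
\]
Here $\mathcal I(v,w)$ is an integral over $[-1,2]\times\triangle$.
Its integrand depends smoothly on $(v,w,Dw)$ and on $t\ge0$, and its first and second derivatives in $(v,w,Dw)$ are uniformly bounded.
As $\eps,t,|v|\to0$ and $\tilde h\to h$, the differential of $\mathcal I$ converges, uniformly in $r$, to
\begin{equation}\label{eq:differential}
(v,w)\mapsto\int_{\Sigma_\Cn}(\partial_nh)\,n\cdot v\dH^3+\int e^{-3s}\langle B,w\rangle\ds .
\end{equation}
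The first term vanishes for our $h$.
Moreover, the linear map $h\mapsto\int(\partial_nh)\,n$ is onto $\R^4$, because $\Cn$ is pointed.
At $t=0$, the functional $\mathcal I$ is linear in $\tilde h$.
Adding a combination of four fixed functions to $h$, we can therefore choose $\tilde h$ such that
\begin{equation}\label{eq:balanced}
\partial_v\mathcal I\big(0,u(S+\cdot)\big)=0\quad\text{at }t=0,
\end{equation}
and such that $\tilde h\to h$ smoothly as $\eps\to0$, uniformly in $r$.

\textit{Step 5: The size of the response.}
For small $t>0$ we have $g'\in\mathcal F$.
Let $\chi'$ be a corresponding partition, with data $(p',u',g',H')$.
Both $\chi$ and $\chi'$ minimize in $\mathcal K(g)\cap\mathcal B$, so~\eqref{eq:monotone} holds.
We have $E_{\bar g}[\chi]=E_g[\chi]$.
Since $\sigma=O(\eps)$ on $\Sigma'\cap\operatorname{supp}\Phi$, we also have $(E_{\bar g}-E_g)[\chi']\ge c\lambda\DD^2$.
Hence
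\begin{equation}\label{eq:response}
c\lambda\DD^2+(E_{g'}-E_{\bar g})[\chi']-(E_{g'}-E_{\bar g})[\chi]\le0 .
\end{equation}

Apply Proposition~\ref{prop:apriori} with the metrics $\bar g$ and $g'$.
For fixed $r$, both $\DD$ and $\|\beta\|_\kappa$ tend to zero with $t$, and so does $p'$.
Once $|p'|\ll r$, the function $\beta$ is supported in $[S-1,S+2]$, and $\|\beta\|_\kappa\le Ctr^\kappa$.
With $\mathsf q:=\DD+tr^\kappa$ and $w:=u'-u$ we obtain
\[
\|w\|_{H^1((s,s+1)\times\triangle)}\le C\mathsf q\,e^{\kappa s}\quad(s\ge3),\qquad|p'|+|H'-H|\le C\mathsf q .
\]
Inserting this into~\eqref{eq:response} gives
\[
\lambda\DD^2\le Ctr^3(\mathsf q\,r^{-\kappa}+\mathsf q\,r^{-1})\le Ctr^2\mathsf q .
\]
If $\DD\ge tr^\kappa$, this implies $\lambda\le Cr^{2-\kappa}$.
We fix $r\le\eps$ so small that this is false.
Then for all small $t$ we have $\mathsf q\le2tr^\kappa$, that is,
\begin{equation}\label{eq:size}
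\|w(S+\cdot)\|_{H^1((s,s+1)\times\triangle)}\le Cte^{\kappa s}\quad(s\ge3-S),\qquad|p'|+|H'-H|\le Ctr^\kappa .
\end{equation}

\textit{Step 6: The sign of the response.}
By~\eqref{eq:balanced} and~\eqref{eq:size}, for fixed $r$ we have
\[
\mathcal I\big(p'/r,u'(S+\cdot)\big)-\mathcal I\big(0,u'(S+\cdot)\big)=o(t)\qquad\text{as }t\to0.
\]
We fix $t\le\eps r$ so small that this difference is at most $\eps t$ in absolute value.
Then~\eqref{eq:response} yields
\begin{equation}\label{eq:rightsign}
\frac1t\Big(\mathcal I\big(0,u'(S+\cdot)\big)-\mathcal I\big(0,u(S+\cdot)\big)\Big)\le\eps .
\end{equation}

Now let $\eps\to0$.
By~\eqref{eq:size}, a subsequence of $w(S+\cdot)/t$ converges weakly in $H^1_{\mathrm{loc}}$ to a function $\hat w$ with the growth required in~\eqref{eq:linear}.
Use~\eqref{eq:diff} with the metric $\bar g$ for both graphs.
Since $\chi'$ is stationary for $g'$, the left-hand side equals $-t\,\partial_w\mathcal I[e^{3s}\zeta]$ in the shifted variable.
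Divide by $t$.
By~\eqref{eq:size}, the remainder and the term with $H'-H$ disappear in the limit.
By~\eqref{eq:differential}, we find
\[
\int\big(\langle\dot{\hat w},\dot\zeta+3\zeta\rangle+\J(\hat w,\zeta)+\langle B,\zeta\rangle\big)\ds=0 .
\]
So $\hat w$ is the solution of~\eqref{eq:linear}.
But~\eqref{eq:rightsign} gives $\int e^{-3s}\langle B,\hat w\rangle\ds\le0$, which contradicts~\eqref{eq:wrongsign}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:dirichlet} and~\ref{thm:volume}]
For each exceptional cone $\Cn$, take $\eps(\Cn)$ from Proposition~\ref{prop:nowhere}.
Let $\delta(\Cn)\le\eps(\Cn)/4$ be given by Lemma~\ref{lem:graph} for $\eps(\Cn)/4$.
Since $L^1(B_1)$ is separable, countably many of the open balls with centers $\Cn$ and radii $\delta(\Cn)/2$ cover the set of exceptional cones.

Consider the types formed from these cones, rational $c_*$ and $E_*$, balls $\mathcal B$ with rational radii and centers in a countable dense set,
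and charts obtained from a countable atlas by rational affine maps.
By Proposition~\ref{prop:nowhere}, the complement of the union of the corresponding sets $\mathcal F$ is residual.
Let $g$ belong to this complement, and let $\chi$ be a local minimizer.

Suppose that $\chi$ has an exceptional tangent cone at $p\in D$.
This cone is pointed, and hence unique by Lemma~\ref{lem:unique}.
It lies within $\delta(\Cn)/2$ of one of the selected cones $\Cn$.
Choose one of our charts in which $|g(p)-\Id|<\delta(\Cn)$ and the blow-up at $p$ is at distance less than $\delta(\Cn)$ from $\Cn$.
By Lemma~\ref{lem:graph}, $\chi$ is an $\eps(\Cn)$-graph with center $p$ at all small scales.
After a rational dilation about a rational point close to $p$, property ii) holds.
Property i) holds for suitable $\mathcal B$ and $E_*$, since $\chi$ is a local minimizer.
So $g$ lies in one of the sets $\mathcal F$, a contradiction.

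Hence all tangent cones of $\chi$ in $D$ are simplicial.
They are unique by Theorem~\ref{thm:reg} and Lemma~\ref{lem:unique}.
\end{proof}

\section{Appendix}

\subsection{Regularity of local minimizers}

We use the following standard facts, see~\cite{Almgren} and~\cite[Part IV]{Maggi}.
In $D$, a local minimizer is stationary up to constant mean curvatures, which vanish in the Dirichlet problem.
It is also almost minimizing: there is $\Lambda_*$ such that $E_g[\chi]\le E_g[\tilde\chi]+\Lambda_*\|\tilde\chi-\chi\|_{L^1}$ for all modifications $\tilde\chi$ in sufficiently small balls.
Tangent cones exist and are minimizing cones.

In normal coordinates at a point with a tangent cone whose link is $\Gamma$, the monotonicity formula and the first variation in the radial direction give, for almost every small $\rho$,
\begin{equation}\label{eq:monformula}
\int_{\Sigma\cap B_\rho}\frac{|y\cdot n|^2}{|y|^5}\dH^3\le C\big|\rho^{-2}\mathcal H^2(\Sigma\cap\partial B_\rho)-\mathcal H^2(\Gamma)\big|+C\rho .
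\end{equation}

Part i) of the next theorem is Taylor's classification~\cite{Taylor}.
Part ii) is the sequential form of the $\eps$-regularity theorems of Allard~\cite{Allard}, Simon~\cite{Simon93}, and Colombo, Edelen, and Spolaor~\cite{CES},
which treat the orders $1$, $2$, and $3$, respectively.
For the Riemannian setting, see also~\cite[Section 2.8]{MN1}.
The functions below are the linear functions $q_i\cdot y$ composed with the diffeomorphisms that straighten the interfaces.

\begin{theorem}\label{thm:reg}
There is $\alpha\in(0,\frac14]$ such that the following holds.
\begin{itemize}[leftmargin=0.7cm]
\item[i)] A minimizing cone in $\R^4$ which is not pointed is simplicial of order at most three.
\item[ii)] Let $\chi^m$ be restrictions of local minimizers to coordinate balls in $D$, rescaled to $B_1$,
such that the metrics converge smoothly to the Euclidean one and the almost-minimality constants tend to zero.
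Let $\chi^m\to\chi$ in $L^1$, and suppose that $\chi$ has a simplicial tangent cone of order at most three at $y\in B_1$.
Then, in a neighborhood of $y$ and along a subsequence, only the phases of this cone occur, and they are given by
$\{\phi^m_i=\max_k\phi_k^m\}$ for $\chi^m$ and by $\{\phi_i=\max_k\phi_k\}$ for $\chi$.
The $\phi_i^m$ are bounded in $C^{1,2\alpha}$ and converge to $\phi_i$ in $C^1$,
and the $\nabla\phi_i(y)$ are the vertices of a regular simplex with unit edges.
\end{itemize}
\end{theorem}

In particular, ii) applies at every point $y\neq0$ if $\chi$ is a minimizing cone.

\subsection{The second variation}

The smoothness statement below is due to Kinderlehrer, Nirenberg, and Spruck~\cite{KNS}.
For the formula, see~\cite{HMRR,MN1} and~\cite[(1.1)--(1.2)]{MX}.

\begin{theorem}\label{thm:second}
The sheets of the link $\Gamma$ are smooth up to the triple curves, away from the tetrahedral points.
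Let $Z$ be a smooth vector field on $S^3$ which vanishes near these points, and let $f=Z\cdot n$.
Then the second variation of area in the direction $Z$ is
\begin{equation}\label{eq:second}
\sum_{\text{sheets }\Gamma'}\Big(\int_{\Gamma'}|\nabla^\Gamma f|^2-(2+|A|^2)f^2-\int_{\partial\Gamma'}\bar A_{\Gamma'}f^2\Big).
\end{equation}
Along each triple curve, the three coefficients $\bar A_{\Gamma'}$ sum to zero, and they vanish if $A\equiv0$.
\end{theorem}

By approximation in $H^1(\Gamma)$, the formula extends to Lipschitz fields.
Since $\Gamma$ is stationary, it therefore computes $\J(w,w)$, with $f=w^\perp$, for every Lipschitz $w\in\HH$ which vanishes near the corners of $\triangle$.

\end{document}
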